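\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\V}{\mathsf V}
\newcommand{\e}{{\rm e}}
\newcommand{\pf}{\noindent{\em Proof}. }
\newcommand{\eop}{\hfill$\diamond$\medskip}

\begin{document}

\title{One Force, How Many Solutions?\\ The Kaplan--Yorke Formula per Unit Length\\ for SPDEs with Additive White Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider reaction-diffusion systems on the line driven by additive space-time white noise, with no monotonicity condition on the drift. An invariant measure comes from a non-anticipating stationary solution exactly when its sample measures are point masses. We determine the size of the sample measures in the chaotic case. In every ergodic regime the Lyapunov exponents have a density per unit length. If a positive density of them is positive, the sample measures have an exact dimension per unit length, and it is given by the Kaplan--Yorke formula. The noise may be arbitrarily weak, and no hyperbolicity or mixing is assumed. The nonlinearity has to satisfy an explicit non-degeneracy condition, which holds for the complex Ginzburg--Landau equation with saturation.
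\end{abstract}

\noindent\textbf{Keywords:} stochastic partial differential equations, stationary solution, random dynamical systems, sample measures, Lyapunov exponents, extensive chaos.

\smallskip
\noindent AMS subject classifications: 60H15, 37H15, 37L30, 37L55.

\section{Introduction}

Let $\varphi$ be a random dynamical system over $(\Omega,\mathscr F,P,(\theta_t))$. A stationary solution is a random variable $Y$ with $\varphi(t,\omega)Y(\omega)=Y(\theta_t\omega)$. An invariant measure of the Markov semigroup always provides a weaker object, namely the conditional law $\mu_\omega$ of the present state given the force. These \emph{sample measures} satisfy
\begin{equation}
\varphi(t,\omega)\mu_\omega=\mu_{\theta_t\omega}
\end{equation}
(Arnold \cite{ar}). For the Ornstein--Uhlenbeck equation they are point masses: one force, one solution. Zhang and Zhao \cite{zz} obtained stationary solutions for a large class of SPDEs on the whole space from infinite horizon backward doubly stochastic differential equations. Their monotonicity condition makes any two solutions approach each other. As they point out, a general invariant measure need not come from a stationary solution, and in turbulent regimes one does not expect it to. The question is then how many solutions correspond to one force.

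In finite dimensions there is a good answer. With negative Lyapunov exponents the sample measures are atomic (Le Jan \cite{lj}). With a positive exponent and sufficiently rich noise, Ledrappier and Young \cite{ly} proved that their dimension is given by the formula of Kaplan and Yorke \cite{ky}.

On an unbounded domain the dimension is infinite, and one asks for its density. Ruelle \cite{ru} raised the question of a density of Lyapunov exponents. The Kaplan--Yorke formula applied to this density has become the usual measure of extensive chaos (Grassberger \cite{gr}, Cross and Hohenberg \cite{ch}). Whether it really gives a dimension is stated as open in Greenside's survey \cite{gs}. Collet and Eckmann \cite{ce} proved that the Ginzburg--Landau attractor has $\varepsilon$-entropy of order $\log(1/\varepsilon)$ per unit volume. For the stochastic equation, Eckmann and Hairer \cite{eh} and Rougemont \cite{ro} constructed invariant measures, and \cite{ro} contains inequalities between densities of entropy and dimension. To our knowledge, the formula itself has not been proved for any SPDE on an unbounded domain.

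The purpose of this paper is to prove it for the systems
\begin{equation}\label{spde}
\partial_tu=A\,\partial_z^2u+f(u)+\xi,\qquad z\in\R,\quad u\in\R^m,
\end{equation}
where $\xi$ is an $\R^m$-valued space-time white noise. Any positive noise amplitude reduces to this case by scaling $u$. Let $\lambda(\cdot)$ be the Lyapunov exponents in decreasing order, indexed by their number per unit length, and let
\begin{equation}\label{ky}
D=\sup\Big\{d\geq0:\ \int_0^d\lambda(a)\,da\geq0\Big\}.
\end{equation}
Theorem \ref{main} says that in a chaotic regime an $\varepsilon$-ball around a typical state, observed on a long interval $\Lambda$, has sample measure $\varepsilon^{(D+o(1))|\Lambda|}$.

The upper bound on the dimension adapts the covering argument of Douady and Oesterl\'e \cite{do} and Constantin and Foias \cite{cf}. The lower bound is the main point. The proof in \cite{ly} uses invariant manifolds, which are not available when the Lyapunov spectrum may be continuous. We estimate instead the relative entropy needed to bring two solutions together. If their difference behaves locally like $\e^{-st-\kappa z}$, the cost per unit space-time area is at least a convex function $\Phi(s,\kappa)$, which is a form of the entropy potential of Lepri, Politi and Torcini \cite{lpt}. Convexity then gives (\ref{ky}).

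Two difficulties are specific to (\ref{spde}). First, additive noise cancels from the equation for the difference, so all transversality must come from the curvature of $f$. Second, the difference could become small very quickly by moving to high frequencies. We show that this has a superlinear cost. The principle that noise keeps a linear parabolic equation away from high frequencies appears, for multiplicative noise on a torus, in Hairer and Rosati \cite{hr}.

The result has three limitations. The space dimension is one, and $f$ is globally Lipschitz as in \cite{zz}. As in \cite{ly}, we do not decide for which $f$ the exponents are positive. Finally, if the top of the Lyapunov spectrum is an atom exactly at zero, we obtain only the upper bound.

In Section 2 we state the results and deduce the lower bound from an estimate on the cost of approach. Section 3 treats the Lyapunov density and the upper bound. The cost estimate is proved in Sections 4--6.

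\section{The dimension per unit length of the sample measures}

We assume the following conditions.
\begin{description}
\item[(A.1).] The matrix $A+A^*$ is positive definite, and $f\in C^4(\R^m;\R^m)$ has bounded derivatives of orders $1$ to $4$.
\item[(A.2).] There is a constant $C$ such that for all $x,y\in\R^m$ and all unit vectors $\phi\in\R^m$,
$$|\phi^*(f'(x)-f'(y))|+|\phi^*(f''(x)-f''(y))|\geq \frac{|x-y|}{C(1+|x|+|y|)^C}.$$
\end{description}

\begin{defi}
A \emph{regime} is the law $\PP$ of a continuous field $u$ on $\R^2$ with the following properties.
\begin{enumerate}
\item $u$ is a mild solution of (\ref{spde}), and for every $t$ the noise after time $t$ is independent of $u$ up to time $t$.
\item $\PP$ is invariant and ergodic under the shifts by $\Z^2$.
\item $\sup_wE|u(w)|^p<\infty$ for all $p$.
\end{enumerate}
The sample measure $\mu_\xi$ is the conditional law of $u(0,\cdot)$ given $\xi$.
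\end{defi}

Note that $\xi$ is a function of $u$. We fix a regime from now on.

\begin{rmk}\rm
Suppose $f$ is a bounded perturbation of a linear map with negative definite symmetric part. Then the Krylov--Bogolyubov argument and ergodic decomposition give a regime. An example, with $\R^2=\mathbb C$, is
$$\partial_tu=(1+i\alpha)\partial_z^2u+u-(1+i\beta)\frac{|u|^2u}{1+\epsilon|u|^2}+\sigma\xi,\qquad 0<\epsilon<1,\quad\sigma>0.$$
It satisfies (A.1) and (A.2) for all real $\alpha,\beta$.

To check (A.2), rotate and rescale so that the nonlinear part of $\phi^*f$ becomes $\psi=q\,{\rm Re}\,u$, where $q=(1+|u|^2)^{-1}$. With $\partial=\partial/\partial u$,
$$2\partial\psi=q^2-(\bar uq)^2,\qquad\partial^2\psi=-2\bar uq\,\partial\psi,\qquad\Delta\psi=-8q^3\,{\rm Re}\,u .$$
For $u\neq\pm1$ the first two formulas recover $\bar uq$, then $q$, and hence $u$, smoothly from the derivatives of $\psi$. At $\pm1$ the function $\partial\psi$ has non-degenerate zeros, and the sign of $\Delta\psi$ tells them apart. So $(\psi',\psi'')$ is an injective immersion. The norm of its difference quotient therefore extends to a positive continuous semialgebraic function of the base point, the direction and the distance. Such a function has a polynomial lower bound.
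\end{rmk}

We write $w=(t,z)$, use the parabolic distance $d(w,w')=|t-t'|^{1/2}+|z-z'|$, and put $Q_\rho(w)=[t-\rho^2,t]\times[z-\rho,z+\rho]$. For $w\in\Z^2$ let $C_w=w+[-1,0]^2$.

A \emph{potential} is a measurable matrix field $c$ with $|c|\leq\sup|f'|$. Let $\Gamma^c$ be the fundamental solution of $\partial_tU=A\partial_z^2U+cU$, and write $\Gamma^0=G_{t-t'}(z-z')$. By Duhamel's formula, with $\tau=t-t'$,
\begin{equation}\label{gauss}
|\Gamma^c(t,z;t',z')|+\tau^{-1}|(\Gamma^c-\Gamma^0)(t,z;t',z')|\leq C\tau^{-1/2}\e^{C\tau-(z-z')^2/(C\tau)} .
\end{equation}
We also use the standard interior estimate: for $\rho\leq1$, a solution $U$ on $Q_\rho(w)$ is Lipschitz for $d$ on $Q_{\rho/2}(w)$ with constant $C\rho^{-1}\sup|U|$. The same holds for the adjoint equation, and hence for $\Gamma^c$ in its second variable.

Let $M_{j,n}$ be the operator on $L^2(\R;\R^m)$ with kernel $\Gamma^{f'(u)}(n,\cdot\,;j,\cdot)$. For $p=(s,\kappa)\in\R^2$ and a Hilbert--Schmidt operator $X$, set
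$$M^p_{j,n}=\e^{s(n-j)}\e^{\kappa z}M_{j,n}\e^{-\kappa z},\qquad \V(X)=\tfrac12\log\det(1+X^*X).$$

\begin{prop}\label{dos}
There is a deterministic convex function $\Phi:\R^2\to[0,\infty)$, with $\Phi(s,0)\to0$ as $s\to-\infty$, such that for every $H$
$$E\sup_{|p|\leq H}\Big|\frac{\V(1_{[0,\ell]}M^p_{0,n})}{n\ell}-\Phi(p)\Big|\longrightarrow0\qquad\text{as }n\to\infty,\ \ell/n\to\infty .$$
Moreover $\V(1_{[0,\ell]}M^p_{0,n})\leq C_Hn(\ell+n)$ for $|p|\leq H$.
\end{prop}

Consequently $\Phi(s,0)=\int(\lambda+s)^+\mathcal N(d\lambda)$ for a unique measure $\mathcal N$, the \emph{Lyapunov density}. To explain the name, differentiate the convex functions above in $s$. One finds that $\ell^{-1}$ times the number of singular values of $1_{[0,\ell]}M_{0,n}$ above $\e^{n\lambda}$ tends to $\mathcal N((\lambda,\infty))$ in probability, unless $\lambda$ is an atom.

The function $\lambda(\cdot)$ in (\ref{ky}) is the decreasing rearrangement of $\mathcal N$. Thus $\int_0^d\lambda=\inf_s(\Phi(s,0)-sd)$, and (\ref{ky}) reads
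\begin{equation}
D=\inf_{s>0}\frac{\Phi(s,0)}s .
\end{equation}

Let $\Lambda$ range over the intervals $[0,|\Lambda|]$ of integer length. Let $\|\cdot\|_\Lambda$ be the $L^q$ norm for the normalized Lebesgue measure on $\Lambda$, with any fixed $q\in[1,\infty]$. Define
$$d(\varepsilon,\Lambda)=\frac{\log\mu_\xi\{y:\|y-u(0,\cdot)\|_\Lambda\leq\varepsilon\}}{|\Lambda|\log\varepsilon}.$$

\begin{thm}\label{main}
Assume {\rm(A.1)} and {\rm(A.2)}, and suppose $\mathcal N((0,\infty))>0$. Then $0<D<\infty$, and for every $\eta>0$
\begin{equation}\label{concl}
\lim_{\varepsilon\to0}\ \limsup_{|\Lambda|\to\infty}\ \PP\big(|d(\varepsilon,\Lambda)-D|>\eta\big)=0 .
\end{equation}
If instead $\mathcal N([0,\infty))=0$, then {\rm(\ref{concl})} holds with $D=0$.
\end{thm}

In the first case the regime is therefore not given by a stationary solution. Any random set carrying $\mu_\xi$, such as a random attractor, then has $\varepsilon$-entropy at least $(D-o(1))\log(1/\varepsilon)$ per unit length.

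One half of the theorem needs only (A.1). It is proved in Section 3, together with Proposition \ref{dos}.

\begin{prop}\label{upper}
For every $\eta>0$, $\lim_{\varepsilon\to0}\limsup_{|\Lambda|\to\infty}\PP(d(\varepsilon,\Lambda)>D+\eta)=0$.
\end{prop}

For the other half we consider pairs of solutions. Fix a time $t_-<-1$ close to $-1$; it is chosen in Lemma \ref{entropy}. A \emph{two-point law} is a law of a pair $(x,y)$ such that:
\begin{itemize}
\item each of $x$ and $y$ has law $\PP$, and they have the same noise after time $t_-$;
\item for every $t\geq t_-$, the noise after $t$ is independent of $\mathscr F_t=\sigma(x,y\text{ up to time }t)$.
\end{itemize}
After $t_-$ the difference $v=y-x$ solves
\begin{equation}\label{diff}
\partial_tv=A\partial_z^2v+f(x+v)-f(x).
\end{equation}
Relative entropy is denoted by ${\rm Ent}$. We often use the inequality
\begin{equation}\label{dv}
E_\QQ g\leq{\rm Ent}(\QQ|\PP')+\log E_{\PP'}\e^g .
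\end{equation}

\begin{defi}
A \emph{sequence of cost $\mathsf c$} consists of two-point laws $\PP_\nu$, laws $\QQ_\nu$, integers $T_\nu\to\infty$, numbers $1\leq L_\nu\leq T_\nu$, and intervals $\Lambda_\nu$ with $|\Lambda_\nu|/T_\nu\to\infty$. We require that the two marginals of $\QQ_\nu$ have uniformly bounded densities with respect to $\PP$, and that
$$\limsup_\nu\frac{{\rm Ent}(\QQ_\nu|\PP_\nu)}{T_\nu|\Lambda_\nu|}\leq\mathsf c .$$
\end{defi}

We usually drop the index $\nu$. The \emph{depth} of a compact set $C\subset\R^2$ is
$$r(C)=\min\{L,\,-\log\sup\nolimits_C|v|\},$$
and we write $r(w)=r(C_w)$. The negative part of $r(w)$ has bounded moments under $\QQ_\nu$. Let $w_\nu$ be an independent uniform point of $W=\{0,\dots,T-1\}\times\{1,\dots,|\Lambda|\}$. Let $\bar r_t$ be the average of $E_{\QQ_\nu}r(t,z)$ over $z=1,\dots,|\Lambda|$.

The next theorem is proved in Sections 4--6.

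\begin{thm}\label{cost}
Assume {\rm(A.1)} and {\rm(A.2)}, and consider a sequence of cost $\mathsf c$.
\begin{enumerate}
\item[\rm(i)] For each $j\in\Z$, the increments $r(w_\nu+(1,j))-r(w_\nu)$ are bounded in $L^1$, and their positive parts are uniformly integrable.
\item[\rm(ii)] Suppose that $\Phi(s,\kappa)\geq a+b(s+b'\kappa)$ on $\R^2$, with $a\geq0$ and $b>0$. Put $\pi=\lim_{R\to\infty}\liminf_\nu\QQ_\nu(R\leq r(w_\nu)\leq L-R)$. Then
\begin{align}
\mathsf c&\geq a\pi+b\liminf_\nu\frac{\bar r_T-\bar r_0}T,\label{c1}\\
\mathsf c&\geq b\liminf_\nu\frac1T\Big(\bar r_T-\frac1T\sum_{t=0}^{T-1}\bar r_t\Big).\label{c2}
\end{align}
\end{enumerate}
\end{thm}

Our small probability estimates come from the following form of Girsanov's theorem. For a smooth $h$ with compact support, put $\|h\|_*=\|(\partial_t-A\partial_z^2)h\|_{L^2}+\sup|f'|\,\|h\|_{L^2}$.

\begin{lem}\label{girs}
Let $h_a$ be deterministic, linear in $a\in\R^q$ and supported in $\{t>t_1\}$, with $\|h_a\|_*\leq C|a|$. Let $\mathsf g$ be the standard Gaussian measure on $\R^q$, and let $\theta\in(0,1)$. For a solution $u$ with given data at time $t_1$ and any event $\mathcal E$,
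$$P(u\in\mathcal E)\leq C_\theta^{\,q}\big(E\,\mathsf g\{a:u+h_a\in\mathcal E\}\big)^\theta .$$
\end{lem}
\pf The field $u+h_a$ solves (\ref{spde}) with $\xi$ shifted by an adapted field of $L^2$ norm at most $\|h_a\|_*$. Girsanov's theorem and H\"older's inequality give
$$P(u\in\mathcal E)^{1/\theta}\leq \e^{\|h_a\|_*^2/(2-2\theta)}P(u+h_a\in\mathcal E).$$
Integrate over $\{|a|^2\leq2q\}$, which has $\mathsf g$-measure at least $1/2$. \eop

Consider a finite partition of $C([-1,0]^2;\R^m)$ whose elements have boundaries of measure zero for the law of $u|_{C_0}$. Let $Z_w$ be the element containing the translate of $u|_{C_w}$, and write $Z_W=(Z_w)_{w\in W}$. The conditional Shannon--McMillan theorem \cite{wz} states that
\begin{equation}\label{smb}
-|W|^{-1}\log\PP(Z_W\,|\,\xi)\longrightarrow \mathsf h\quad\text{in }L^1
\end{equation}
as both sides of the rectangle $W$ tend to infinity. Here $\mathsf h$ is a constant depending on the partition.

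\begin{lem}\label{entropy}
If $\Phi(0,0)>0$, then $\mathsf h>0$ for some partition.
\end{lem}
\pf Suppose not. By tightness we can choose the $\nu$-th partition so that all its elements have diameter at most $1/\nu$, except one of probability at most $1/\nu$.

Let $\xi^+$ be the noise after $t_-$. Tile $W$ by large fixed rectangles and apply martingale convergence to each of them. This shows that the conditional entropy $H(Z_W|\xi^+)$ is $o(|W|)$. Choose $T\geq\nu$ and $|\Lambda|\geq\nu T$ with $H(Z_W|\xi^+)\leq|W|/\nu$, and put $L=T$.

Let $x$ and $y$ be conditionally independent given $\xi^+$ under $\PP_\nu$, and given $(\xi^+,Z_W)$ under $\QQ_\nu$. Then ${\rm Ent}(\QQ_\nu|\PP_\nu)=H(Z_W|\xi^+)$. So this sequence has cost $0$, and $r(w_\nu)\to\infty$ in probability.

We claim that $\bar r_0=o(T)$. Under $\PP_\nu$, the field $y$ up to time $t_-$ is independent of $x$. Take a smooth $\psi$ supported in $[-1,0]$ with $\|\psi\|_{L^2}=1$, and a finite set $S\subset\Z$. Perturb this part of $y$ by a field $h_a$, switched on during one unit of time, with $h_a(t_-)=\sum_{i\in S}a_i\psi(\cdot-i)$. If $t_-$ is close enough to $-1$, the derivative of
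$$a\longmapsto\big(\langle v(-1),\psi(\cdot-i)\rangle\big)_{i\in S}$$
is everywhere within $1/2$ of the identity in operator norm. So this map is injective, with Jacobian at least $2^{-|S|}$. Lemma \ref{girs} gives
$$\PP_\nu\big(r(0,i)\geq j_i\text{ for }i\in S\big)\leq\prod_{i\in S}C\e^{-j_i/2}.$$
Hence $E_{\PP_\nu}\exp(\frac14\sum_ir(0,i)^+)\leq C^{|\Lambda|}$, and (\ref{dv}) proves the claim.

By Theorem \ref{cost}(i) there is now $\epsilon>0$ such that $\bar r_t\leq T/4$ for $t\leq\epsilon T$ and large $\nu$. Thus $r(w_\nu)\leq L/2$ with probability bounded below, and $\pi>0$. A supporting plane of $\Phi$ at the origin has $a=\Phi(0,0)>0$. It has $b>0$ because $\Phi(-\infty,0)=0$. Then (\ref{c1}) gives $0\geq a\pi$, a contradiction. \eop

\noindent{\em Proof of Theorem \ref{main}}. If $\mathcal N([0,\infty))=0$, then $D=0$ and Proposition \ref{upper} suffices. Suppose that $\mathcal N((0,\infty))>0$, that is, $\Phi(0,0)>0$. Then $D\geq\mathcal N((0,\infty))>0$. It remains to prove the lower bound, for which we may take $q=1$.

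If it fails, there are $\eta>0$, $\varepsilon_\nu\to0$ and $|\Lambda_\nu|\geq1/\varepsilon_\nu$ with $\PP(d(\varepsilon,\Lambda)<D-\eta)\geq\eta$. Put $L=\log(1/\varepsilon)$ and $T=\lceil KL\rceil$, where $K$ is a large constant. Shift time so that the state is observed at time $T-2$.

\smallskip
\noindent\underline{Step 1: a cheap coupling}. Given $\xi$, consider the states whose $\varepsilon$-ball has mass greater than $\mathsf m=\e^{-(D-\eta)L|\Lambda|}$. Run through a countable dense set of centres. Keep a centre if its $2\varepsilon$-ball has mass greater than $\mathsf m$ and its distance from those already kept exceeds $4\varepsilon$. This splits the states under consideration, measurably in $\xi$, into at most $1/\mathsf m$ cells of diameter at most $10\varepsilon$.

Under $\PP_\nu$, let $x$ and $y$ be conditionally independent given $\xi$. Under $\QQ_\nu$, condition $x$ to lie in one of the cells, and let $y$ be a conditionally independent copy given $\xi$ and that cell. The marginal densities are at most $1/\eta$, and Jensen's inequality gives ${\rm Ent}(\QQ_\nu|\PP_\nu)\leq\log(1/\mathsf m)+C_\eta$. So the sequence has cost $(D-\eta)/K$.

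By (\ref{gauss}), the mean of $\sup_{C_{(T,z)}}|v|$, averaged over $z$, is at most $C(\varepsilon+|\Lambda|^{-1})$. Jensen's inequality then gives $\bar r_T\geq L-C$.

\smallskip
\noindent\underline{Step 2: the solutions are usually far apart}. Take a partition with $\mathsf h>0$. Let $\vartheta=K^{-1/2}$, let $\epsilon$ be small, and tile $W$, up to a negligible remainder, by large fixed squares $\Pi$. Call a pattern on a tile typical if its probability given $\xi$ is at least $\e^{-(\mathsf h+\epsilon)|\Pi|}$. Call $y$ good if at most a fraction $\epsilon$ of its tiles are atypical and $\PP(Z_W(y)|\xi)\leq\e^{-(\mathsf h-\epsilon)|W|}$. By (\ref{smb}), for large tiles and large $\nu$, $y$ is good with $\QQ_\nu$-probability at least $1-\vartheta$.

Let $\mathcal E$ be the event that $y$ is good and agrees with $x$ in its patterns on at least a fraction $\vartheta$ of the tiles. Counting the possible patterns of $y$ for given $x$, we get
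$$\PP_\nu(\mathcal E)\leq3^{|W|/|\Pi|}\exp\big(\{(1-\vartheta)(\mathsf h+\epsilon)+C\epsilon-(\mathsf h-\epsilon)\}|W|\big)\leq\e^{-\vartheta\mathsf h|W|/2}.$$
By (\ref{dv}), $\limsup\QQ_\nu(\mathcal E)\leq2D/(K\vartheta\mathsf h)$. So the mean fraction of agreeing tiles is eventually at most $CK^{-1/2}$, with $C$ independent of $K$.

On the other hand, suppose $r(w_\nu)\geq R$. Outside an event whose probability tends to zero as $R\to\infty$, the whole tile of $w_\nu$ has depth at least $R/2$, by Theorem \ref{cost}(i). Outside another such event the two patterns then agree on it, because the partition has null boundaries. Since $r\leq L$ and $L\to\infty$, we obtain
$$\limsup_\nu\frac1{LT}\sum_{t<T}\bar r_t\leq CK^{-1/2}.$$

\smallskip
\noindent\underline{Step 3: conclusion}. We have $\Phi(s,0)\geq Ds$ for all real $s$. Since $\Phi$ is finite and convex, the Hahn--Banach theorem gives $b'$ with $\Phi(s,\kappa)\geq D(s+b'\kappa)$. Now (\ref{c2}) yields
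$$\frac{D-\eta}K\geq\frac DK\,(1-CK^{-1/2}),$$
which is false for large $K$. \eop

\section{The density of Lyapunov exponents and the upper bound}

The number $\e^{\V(X)}$ is the Hilbert--Schmidt norm of the action of $X$ on the exterior algebra. This fact and Fischer's determinant inequality give
\begin{gather*}
\V(XY)\leq\V(X)+\V(Y),\qquad \V(XY),\,\V(YX)\leq\V(\|Y\|X),\\
\V(X)\leq\tfrac12\|X\|_{HS}^2,\qquad \V(1_{I\cup J}X)\leq\V(1_IX)+\V(1_JX).
\end{gather*}
By the Cauchy--Binet formula, $\exp(2\V(1_IM^p_{0,n}))$ is a positive mixture of exponentials of linear functions of $p$. So $\V(1_IM^p_{0,n})$ is convex in $p$.

\medskip
\noindent{\em Proof of Proposition \ref{dos}}. Let $I=[0,\ell]$ and $g_{n,\ell}=\V(1_IM^p_{0,n})$. Define $\Phi(p)=\inf_{n,\ell}Eg_{n,\ell}/(n\ell)$.

Put $\vartheta_j(z)=\exp(-(1+j/n)\,{\rm dist}(z,I))$. Fix $n'$ and $\ell'$, and cut $[0,n]$ into steps $[j,j']$ of length $n'$, with shorter steps at the two ends. Since $\vartheta_n=1$ on $I$ and $\vartheta_0\leq1$,
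$$g_{n,\ell}\leq\sum_{[j,j']}\V(\vartheta_{j'}M^p_{j,j'}\vartheta_j^{-1}).$$
By (\ref{gauss}), each operator on the right has kernel bounded by $C\e^{-{\rm dist}(z,I)/n-|z-z'|}$, where $C$ depends on $n'$ and $p$. Its rows outside $I$ therefore contribute at most $Cn$.

Cut $I$ into intervals $I'$ of length $\ell'$, again with shorter ones at the ends. Removing the weights changes the contribution of $I'$ by at most $C\e^{-{\rm dist}(I',\partial I)}$. Averaging over the positions of the two grids, we obtain
$$g_{n,\ell}\leq\frac1{n'\ell'}\sum_{w\in[0,n)\times[0,\ell)}g_{n',\ell'}\big(u(\cdot+w)\big)+C(n^2+\ell),$$
where the sum is over integer points.

With $n'=\ell'=1$ this is the asserted deterministic bound. In general, the mean ergodic theorem shows that $(g_{n,\ell}/(n\ell)-\Phi(p))^+\to0$ in $L^1$. The mean of $g_{n,\ell}/(n\ell)$ is at least $\Phi(p)$, so convergence in $L^1$ follows. The functions are convex and locally uniformly bounded in $p$, so the convergence is locally uniform. Finally, $\Phi(s,0)\leq Eg_{1,1}\leq C\e^{2s}$. \eop

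\noindent{\em Proof of Proposition \ref{upper}}. We may take $q=\infty$. Fix $s,\eta>0$, let $n$ be large, and tile the line by intervals $I$ of length $\ell=n^2$. Choose $\varepsilon_0$ small in terms of $n$, and put $\varepsilon_j=\varepsilon_0(6\e^{-sn})^j$. Let $J$ be the first index with $C\varepsilon_J\leq\varepsilon$, for a large fixed $C$. Put $t_j=-1-(J-j)n$, and let $\Lambda_j$ be the neighbourhood of $\Lambda$ of radius $(J+1-j)\lceil|\Lambda|^{1/2}\rceil$. Define
$$g_j=\sum_{I\text{ meeting }\Lambda_{j+1}}\V\big(3\sqrt{3\ell}\,\e^{sn}1_IM_{t_j,t_{j+1}}\big).$$
For large $n$ and then large $\Lambda$, the following hold with probability at least $1-\eta$:
\begin{itemize}
\item $\sum_{j<J}g_j\leq(\Phi(s,0)+\eta)nJ|\Lambda|$;
\item the cubes of the $C^{1/3}$ norms of $u(t_0)$ on the unit intervals of $\Lambda_0$ have sum at most $C_\eta|\Lambda|$;
\item $|u(t,z)|\leq|\Lambda|+|z|$ for $t_0\leq t\leq0$.
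\end{itemize}
The first follows from Proposition \ref{dos} and Markov's inequality. The others follow from the standard moment bounds for local H\"older norms.

Fix $\xi$, and sort the trajectories with these properties by the vector $(\lceil g_j\rceil)_j$. The number of classes is polynomial in $|\Lambda|$. Measure distances at time $t_j$ by the largest $L^2$ norm on a unit interval of $\Lambda_j$. By the second property, each class splits into at most $\e^{C'|\Lambda|}$ cells of diameter $\varepsilon_0$ at time $t_0$, with $C'$ independent of $\varepsilon$.

Take a cell of diameter $\varepsilon_j$ at time $t_j$, and linearize about one of its trajectories. Let $v$ be the difference from another trajectory of the cell, and let $3I$ be the concentric triple of $I$. By (\ref{gauss}) and Duhamel's formula, on each $I$ meeting $\Lambda_{j+1}$,
$$v(t_{j+1})=M_{t_j,t_{j+1}}1_{3I}v(t_j)+O(\e^{-n^2}\varepsilon_j+C_n\varepsilon_j^2)+o(1)\qquad(|\Lambda|\to\infty).$$
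The error is at most $\e^{-sn}\varepsilon_j$.

By volume comparison, the image of the unit ball under an operator $X$ with singular values $\sigma_i$ is covered by at most $\prod_{\sigma_i\geq1}3\sigma_i\leq\e^{\V(3X)}$ balls of radius $2$. So the cell splits into at most $\e^{\lceil g_j\rceil}$ cells of diameter $\varepsilon_{j+1}$ at time $t_{j+1}$.

After $J$ steps and one more unit of time, the cells have diameter at most $\varepsilon$ in $L^\infty(\Lambda)$. The logarithm of their number $\mathsf n$ is at most $|\Lambda|((\Phi(s,0)+\eta)nJ+C'+1)$. The cells of conditional probability less than $\e^{-|\Lambda|}/\mathsf n$ have negligible total mass. Finally $nJ/\log(1/\varepsilon)\to(s-n^{-1}\log6)^{-1}$. Since $s$ and $\eta$ are arbitrary and $n$ is arbitrarily large, the proposition follows. \eop

\section{Local perturbations of the noise}

Put $B(x,v)=f'(x+v)-f'(x)$. By (A.1),
\begin{equation}\label{B}
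|B(x,v)-B(x',v')|\leq C(|v||x-x'|+|v-v'|),\qquad|\partial_x^2B(x,v)|\leq C|v| .
\end{equation}
Changing $x$ by a small bump $h$ adds a source close to $B(x,v)h$ to (\ref{diff}). We shall combine $m$ bumps so that they act as a point source in any prescribed direction.

\begin{defi}
Let $\rho$ be a small negative power of $2$, let $\varrho=\rho^3$, and let $\alpha\in\e^\Z$. A \emph{probe} of size $\rho$ and amplitude $\alpha$ consists of a centre $w_0$ and, for $i=1,\dots,m$, the following data:
\begin{itemize}
\item a point $w_i$ with $Q_\varrho(w_i)\subset Q_{2\rho}(w_0)$, and a coordinate vector $e_i$;
\item vectors $x_i\in\rho\Z^m$ and $v_i\in\alpha\rho\Z^m$, with $|x_i|\leq1/\rho$ and $|v_i|\leq10\alpha$.
\end{itemize}
All points lie in $\varrho^2\Z\times\varrho\Z$. The matrix $\mathbf B$ with columns $B(x_i,v_i)e_i$ must satisfy $|\mathbf B^{-1}|\leq\rho^{-4/5}/\alpha$. The probe is \emph{active} if $|x-x_i|\leq m\rho$ and $|v-v_i|\leq m\alpha\rho$ on $Q_\varrho(w_i)$ for every $i$.
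\end{defi}

A unit square contains at most $\rho^{-C}$ probes of given size and amplitude. To find active ones we use the roughness of $x$.

\begin{lem}\label{rough}
There is a random variable $\Theta\geq1$, with finite mean under $\PP$, for which the following hold on $[-3,3]^2$.
\begin{enumerate}
\item[\rm(i)] $|u|\leq\Theta$ and $|u(w)-u(w')|\leq\Theta\,d(w,w')^{2/5}$.
\item[\rm(ii)] For every unit vector $e$ and every dyadic $\rho\leq1/\Theta$, the oscillation of $e\cdot u$ on every cylinder $Q_\rho$ is at least $\rho^{2/3}$.
\end{enumerate}
\end{lem}
\pf Part (i) is the usual H\"older estimate, and its constant has all moments.

For (ii), consider points $(t_j,z)$, $0\leq j\leq K$, with time spacing $\rho^2/(4K)$. Every $Q_\rho$ contains one of $C\rho^{-3}$ fixed such configurations. In the mild formula, $u(t_j,z)$ is the sum of three terms. The first is known at time $t_{j-1}$. The second is an independent Gaussian vector with covariance at least $c_K\rho$. The third is the drift, which is $O(\rho^2)$ in every $L^p$.

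So for fixed $e$, the probability that all $|e\cdot(u(t_j,z)-u(t_0,z))|$ are at most $2\rho^{2/3}$ is at most $C_K\rho^{K/6}$. Take a union bound over the configurations and over a $\rho$-net of vectors $e$, and use (i) to pass to all $e$. For large $K$, property (ii) fails at scale $\rho$ with probability at most $C\rho^2$. Summing over dyadic $\rho$ proves the lemma. \eop

An \emph{$N$-cell} is a rectangle $[(i-1)/N^2,i/N^2]\times[(j-1)/N,j/N]$ with $i,j\in\Z$. For $w\in\Z^2$ define
$$F_N(w)=N+\Theta(x(\cdot+w))+\Theta(y(\cdot+w))+\max|r(C)-r(C')|,$$
where the maximum is over the $N$-cells contained in $w+[-3,3]^2$.

\begin{lem}\label{exist}
There is $C_1\geq10$ such that the following holds for large $N$. Let $C\subset C_w$ be an $N$-cell in $\{t\geq-1\}$ with $r(C)<L$, and let $F\geq F_N(w)$. Then there are a point $w^*$ and an amplitude $\alpha$ such that:
\begin{itemize}
\item $w^*$ lies within distance $1/(4N)$ of $C$, and not later than $C$;
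\item $-1\leq\log\alpha+r(C)\leq F_N(w)$;
\item for every dyadic $\rho\leq F^{-C_1}$, every point of $\varrho^2\Z\times\varrho\Z$ in $Q_{F^{-4}}(w^*)$ is the centre of an active probe of size $\rho$ and amplitude $\alpha$.
\end{itemize}
\end{lem}
\pf We begin with a standard point selection. Start at a maximum point of $|v|$ on $C$. As long as the cylinder $Q_{F^{-3}}$ at the current point contains a point where $|v|$ is more than $\e$ times larger, move there. By the definition of $F_N$, this stops after at most $F$ steps, at a point $w^*$. Put $\alpha=\exp\lfloor\log|v(w^*)|\rfloor$. By the interior estimate, $v$ has Lipschitz constant $CF^3\alpha$ on $Q_{F^{-3}/2}(w^*)$. In particular $|v|\geq\alpha/2$ on $Q_{F^{-4}}(w^*)$.

Let $w_0$ be one of the proposed centres, and let $\phi$ be a unit vector. We claim that
\begin{equation}\label{span}
|\phi^*B(x(w'),v(w'))|\geq\alpha\rho^{3/4}\quad\text{for some }w'\in Q_\rho(w_0).
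\end{equation}
Suppose this fails at $w_0$. By (A.2), some component of $\phi^*B(\cdot,v(w_0))$ has gradient of size at least $\alpha F^{-C}$ at $x(w_0)$. By Lemma \ref{rough}(ii), the linear term of its Taylor expansion is at least $\alpha F^{-C}\rho^{2/3}/2$ at $x(w')$, for some $w'\in Q_\rho(w_0)$. By (\ref{B}), the remainder is at most $C\alpha F^2\rho^{4/5}$, and the variation of $v$ contributes at most $C\alpha F^3\rho$. So (\ref{span}) holds if $C_1$ is large.

Among all columns of the matrices $B(x(w'),v(w'))$, $w'\in Q_\rho(w_0)$, choose $m$ whose determinant has the largest modulus. By Cramer's rule, every other column is a combination of these with coefficients in $[-1,1]$. By (\ref{span}), the matrix they form has an inverse of norm at most $m\rho^{-3/4}/\alpha$. Rounding the points and values to the required lattices changes this matrix by $O(\alpha\rho)$. The resulting probe is active because $F\varrho^{2/5}\ll\rho$ and $F^3\varrho\ll\rho$. \eop

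Fix a smooth $\chi\geq0$ supported in $Q_1(0)$ with $\int\chi=1$. To a probe and a vector $a\in\R^m$ we associate the perturbation
$$h_a(t,z)=\varrho\sum_{i=1}^ma_ie_i\,\chi\Big(\frac{t-t_i}{\varrho^2},\frac{z-z_i}\varrho\Big).$$
It satisfies $\|h_a\|_*\leq C\varrho^{1/2}|a|$. For several probes we concatenate the vectors $a$ and add the perturbations.

Suppose all the probes lie after a time $t_1$, and condition on $\mathscr F_{t_1}$. Then $v$ is a function of $x$, by (\ref{diff}). Let $v^a$ correspond to $x+h_a$. For two parameters $a$ and $a'$ define
$$c=\int_0^1f'\big(x+h_{a'}+v^{a'}+\theta(v^a-v^{a'})\big)d\theta,\qquad\bar B=\int_0^1B\big(x+h_{a'}+\theta h_{a-a'},v^a\big)d\theta .$$
For a parameter vector $e$, let $U_e$ solve
\begin{equation}\label{U}
\partial_tU_e=A\partial_z^2U_e+cU_e+\bar Bh_e,\qquad U_e(t_1)=0 .
\end{equation}
Then $v^a-v^{a'}=U_{a-a'}$. If $a'=a$, then $U_e$ is the derivative of $v^a$ in the direction $e$.

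Suppose a probe is active for both $a$ and $a'$. Then $\bar B=B(x_i,v_i)+O(\alpha\rho)$ on $Q_\varrho(w_i)$. For $e\in\R^m$ belonging to this probe, put $b=\varrho^4\mathbf Be$. For every Lipschitz function $\psi$ on $Q_{2\rho}(w_0)$ we obtain
\begin{equation}\label{point}
\Big|\iint\psi\cdot\bar Bh_e-\psi(w_0)\cdot b\Big|\leq C\rho^{1/5}|b|\,\big(\sup|\psi|+{\rm Lip}\,\psi\big),\qquad|b|\geq\alpha\rho^{13}|e| .
\end{equation}
So the probe acts as a point source of strength $b$.

Now fix times $t_1<t_0<t_2$. A \emph{test} $\tau$ consists of three things:
\begin{itemize}
\item finitely many probes of a common size $\rho$, located at times in $(t_1,t_0]$, with $q_\tau\leq1/\rho$ parameters in all;
\item an event $\mathcal E_\tau\in\mathscr F_{t_2}$, on which these probes are active;
\item a number $\gamma_\tau$, called the \emph{gain}.
\end{itemize}
The choice of a test may depend on $\mathscr F_{t_1}$.

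Consider a finite family of tests in which probes of different tests have disjoint supports. Suppose that each test has a subspace $E_\tau\subset\R^{q_\tau}$ of some dimension $k_\tau$, a linear map $\Pi_\tau$ with values in $\R^{k_\tau}$, a set $Y_\tau\subset\R^{k_\tau}$, and a number $\lambda_\tau>0$. These objects may also depend on the values of $x$ at times $t\geq t_0$, which the perturbations do not change. We call the family \emph{separated} if the following hold.
\begin{description}
\item[(T.1).] On $\mathcal E_\tau$ we have $\Pi_\tau v(t_2)\in Y_\tau$ and $\lambda_\tau^{-k_\tau}|Y_\tau|\leq\e^{-\gamma_\tau}$.
\item[(T.2).] If $x+h_a$ and $x+h_{a'}$ belong to all the events, then for every $\tau$ and every $e\in E_\tau$,
$$|\Pi_\tau U_e(t_2)|\geq\lambda_\tau|e|,\qquad\sum_{\tau'\neq\tau}|\Pi_{\tau'}U_e(t_2)|\leq\tfrac12|\Pi_\tau U_e(t_2)| .$$
\end{description}

\begin{prop}\label{volume}
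For a two-point law, a separated family and $\theta\in(0,1)$,
$$P\Big(\bigcap_\tau\mathcal E_\tau\,\Big|\,\mathscr F_{t_1}\Big)\leq\prod_\tau C_\theta^{\,q_\tau}\e^{-\theta\gamma_\tau}.$$
\end{prop}
\pf Fix $x$ and the component of $a$ orthogonal to $\bigoplus E_\tau$. Let $\mathcal A$ be the set of values of the remaining component for which $x+h_a$ lies in all the events. By (T.2), the $C^1$ map $\Psi(a)=(\Pi_\tau v^a(t_2))_\tau$ satisfies
$$\sum_\tau|\Psi_\tau(a)-\Psi_\tau(a')|\geq\tfrac12\sum_\tau\lambda_\tau|a_\tau-a'_\tau|\qquad\text{on }\mathcal A.$$
So it is injective there.

At a point of $\mathcal A$, its derivative has the form $(1+R)\,{\rm diag}(D_\tau)$. Here $|\det D_\tau|\geq\lambda_\tau^{k_\tau}$, and $R$ has norm at most $1/2$ for the norm $\sum_\tau|\cdot|$. Hence the Jacobian is at least $\prod(\lambda_\tau/2)^{k_\tau}$. By (T.1) and the change of variables formula, $|\mathcal A|\leq\prod2^{k_\tau}\e^{-\gamma_\tau}$. The Gaussian density is at most $1$, so Lemma \ref{girs} finishes the proof. \eop

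We use the proposition in the following way. Suppose we have finitely many locations, each with a countable list of tests, and that any choice of at most one test per location is separated. Let $\gamma(i)$ be the largest gain among the tests at location $i$ whose events occur, or $0$ if none of these gains is positive. Expanding the product over locations gives
\begin{equation}\label{expo}
E\Big[\exp\Big(\theta'\sum_i\gamma(i)\Big)\Big|\mathscr F_{t_1}\Big]\leq\prod_i\Big(1+\sum_{\tau\text{ at }i}C_\theta^{\,q_\tau}\e^{-(\theta-\theta')\gamma_\tau}\Big),\qquad0<\theta'\leq\theta .
\end{equation}
These bounds multiply over non-overlapping time intervals $[t_1,t_2]$.

\section{The decay of the difference of two solutions in unit time}

In this section we prove Theorem \ref{cost}(i). The idea is that $k$ neighbouring probes create $k$ independent multipoles. For $v$ to become very small, all of them must cancel. The next lemma uses the spectral gaps of the heat equation in similarity variables, as in Gallay and Wayne \cite{gw}.

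\begin{lem}\label{multi}
For every $k$ there are $N_k$ and $C_k$ such that the following holds for $N\geq N_k$. Let $\rho_1\leq N^{-4}$. Consider $k$ probes of size $\rho=\rho_1^{10}$ and amplitude $\alpha$, centred at $(t_*,z_*+i\rho_1)$, $0\leq i<k$. Let $1\leq N^2(t_2-t_*)\leq3$, and let $J\subset z_*+[-3/N,3/N]$ be an interval of length $1/N$.

Then there is a linear map $\Pi:C(J;\R^m)\to\R^{mk}$ of norm at most $C_k/N$ with the following property. Every solution of {\rm(\ref{U})} whose sources satisfy {\rm(\ref{point})}, with any potential $c$ and any $e\in\R^{mk}$, obeys
$$|\Pi U_e(t_2)|\geq\alpha\rho^{C_k}|e|,\qquad|U_e(t_2,z)|\leq C_kN\,|\Pi U_e(t_2)|\,\e^{-N|z-z_*|/2}.$$
\end{lem}
\pf Put $\mathcal U_\sigma(\zeta)=\sigma U_e(t_*+\sigma^2,z_*+\sigma\zeta)$. We regard it as an element of the space $\mathcal B$ of continuous functions with norm $\sup\e^{|\zeta|}|\mathcal U(\zeta)|$. Without potential, the passage from scale $\sigma$ to scale $\lambda\sigma$ is given by
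$$S_\lambda\mathcal U(\zeta)=\int G_{1-\lambda^{-2}}(\zeta-\zeta'/\lambda)\,\mathcal U(\zeta')\,d\zeta' .$$

Split $\mathcal B=\mathcal B^0\oplus\mathcal B^1$. The space $\mathcal B^0$ consists of the functions $\sum_{j<k}\partial^jG_1\,m_j$ with $m_j\in\R^m$, and carries the Euclidean norm of the coefficients. The space $\mathcal B^1$ consists of the functions whose moments of order less than $k$ vanish. Both spaces are invariant, and $S_\lambda$ multiplies $m_j$ by $\lambda^{-j}$. Taylor expansion in $\zeta'/\lambda$ shows that $S_\lambda$ has norm at most $C_k\lambda^{-k}$ on $\mathcal B^1$ for $\lambda\geq2$. By (\ref{gauss}), up to time $t_2$ the potential changes $S_\lambda$ by an operator of norm at most $C_\lambda N^{-2}$.

By (\ref{point}) and the interior estimate,
$$\mathcal U_{\rho_1}=\sum_{i<k}G_1(\cdot-i)\,b_i+O(\rho_1|b|)\quad\text{in }\mathcal B .$$
The first $k$ moments of the sum determine $b$, by the invertibility of the Vandermonde matrix. So for a constant $K$ depending on $k$, we have $|\mathcal U^0_{\rho_1}|\geq|b|/K$ and $\|\mathcal U^1_{\rho_1}\|\leq K|\mathcal U^0_{\rho_1}|$.

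Given $\epsilon\in(0,1)$, choose $\lambda_0$ large and then $N$ large. A step with $\lambda\in[\lambda_0,\lambda_0^2]$ then maps the cone $\|\mathcal U^1\|\leq K|\mathcal U^0|$ into the cone $\|\mathcal U^1\|\leq\epsilon|\mathcal U^0|$. It multiplies $|\mathcal U^0|$ by at least $\lambda^{-k}$. Such steps lead from $\rho_1$ to $\sigma=(t_2-t_*)^{1/2}$, where we obtain
$$|\mathcal U_\sigma^0|\geq\rho_1^k|b|/K,\qquad\|\mathcal U_\sigma^1\|\leq\epsilon|\mathcal U_\sigma^0| .$$

The functions in $\mathcal B^0$ are analytic. So restriction to a subinterval of $[-3,3]$ of length at least $1/2$ is injective on $\mathcal B^0$, uniformly in the subinterval. Let $\Pi U$ be the coefficient vector of the orthogonal projection of $\mathcal U_\sigma$ onto $\mathcal B^0$ in $L^2((J-z_*)/\sigma)$. For small $\epsilon$ we have $|\Pi U_e(t_2)|\geq|\mathcal U^0_\sigma|/2$, and both estimates follow. \eop

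A \emph{successor} of an $N$-cell $C$ is one of the three $N$-cells of the next time row that touch $C$. For $t\in N^{-2}\Z$ and $i\in\Z$, let $X(t,i)$ be the largest value of $(r(C')-r(C))^+$. Here $C$ runs over the $N$-cells in $[t-N^{-2},t]\times[i-1,i]$, and $C'$ over their successors. Let $S_N(w)$ be the sum of the $N^2$ numbers $X(t,i)$ that belong to $C_w$. We write $\langle\cdot\rangle$ for the $\QQ_\nu$-mean averaged over $W'=\{0,\dots,T\}\times\{-|\Lambda|,\dots,2|\Lambda|\}$.

\begin{prop}\label{ui}
For every $k$ and all sufficiently large $N$,
$$S_N\leq C_{k,N}\log F_N+Y,\qquad Y\geq0,\qquad\limsup_\nu\langle Y\rangle\leq\frac{C_0(1+\mathsf c)}k,$$
where $C_0$ is an absolute constant. Moreover $\limsup_\nu\langle F_N\rangle<\infty$.
\end{prop}
\pf At the location $(t,i)$ take $t_1=t-2N^{-2}$, $t_0=t$ and $t_2=t+N^{-2}$. A test is specified by the following data:
\begin{itemize}
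\item a cell $C$ as above and a successor $C'$, whose upper edge is $J$;
\item $k$ probes as in Lemma \ref{multi}, with $|\log\alpha+r(C^-)|\leq1/\rho$, where $C^-$ is the cell two rows below $C$;
\item an integer $j\geq C'_k\log(1/\rho)$, where $C'_k$ is a large constant.
\end{itemize}
Note that $r(C^-)$ is $\mathscr F_{t_1}$-measurable. The event of the test is that the probes are active and $\sup_J|v(t_2)|\leq\alpha\e^{1-j}$.

By Lemma \ref{multi}, (T.1) holds with $E_\tau=\R^{mk}$, $\lambda_\tau=\alpha\rho^{C_k}$ and gain $\gamma_\tau=kj/2$. The same lemma gives (T.2) for large $N$, provided the indices $i$ are congruent modulo $3$.

For given $\rho$ and $j$ there are at most $\rho^{-C_k}$ tests at a location. Take $\theta=1/2$ and $\theta'=1/4$ in (\ref{expo}). If $C'_k$ is large, each factor on its right side is at most $1+N^{-2}$. Split the locations into nine classes, according to $i$ and $N^2t$ modulo $3$, and apply (\ref{dv}) to each class. We find that the sum $\hat\gamma(w)$ of the gains $\gamma(t,i)$ in $C_w$ satisfies $\limsup\langle\hat\gamma\rangle\leq C(1+\mathsf c)$, with an absolute constant $C$.

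Now suppose $X(t,i)\geq C''_k\log F_N(w)$, with $C''_k$ large. Apply Lemma \ref{exist} with a dyadic $\rho_1$ comparable to $F_N(w)^{-C_1}$. It produces a test whose event occurs, with $j=\lfloor X(t,i)\rfloor$. Therefore, in all cases,
$$X(t,i)\leq C''_k\log F_N(w)+1+2\gamma(t,i)/k .$$
Summation gives the first assertion, with $Y=2\hat\gamma/k$.

For the second assertion, the oscillation in the definition of $F_N$ is bounded by a sum of terms $|r(C')-r(C)|$ over nearby cells and their successors. Use the identity $|a|=2a^+-a$. The signed increments telescope. The boundary terms have mean $O_N(L(T+|\Lambda|))=O_N(|W'|)$. Hence, for large $\nu$,
$$\langle F_N\rangle\leq C_N(1+\langle S_N\rangle)\leq C(1+\log\langle F_N\rangle).$$
Since $\langle F_N\rangle$ is finite for each $\nu$, it is bounded. \eop

\noindent{\em Proof of Theorem \ref{cost}{\rm(i)}}. Let $N\geq|j|$. Start from an $N$-cell in $C_w$ of depth $r(w)$. A chain of $N^2$ successors leads from it into $C_{w+(1,j)}$. So $(r(w+(1,j))-r(w))^+$ is bounded by the sum of $S_N$ over at most $2(|j|+1)$ neighbouring unit squares.

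By Proposition \ref{ui}, for every $k$ this sum is at most a variable bounded in $L^2$ plus a variable of mean $O(1/k)$. This gives uniform integrability. The $L^1$ bound follows from the bound on $\langle F_N\rangle$. \eop

\section{The cost of a prescribed rate of approach}

Consider the following variables, with $w_\nu$ taken as the origin:
\begin{itemize}
\item the fields $r(w)-r(0)$ and $F_N(w)$, for $w\in\Z^2$ and all large $N$;
\item the fields $r(w)\in(-\infty,\infty]$ and $L-r(w)\in[0,\infty]$;
\item the number $\mathfrak t\in[0,1]$, which is the time coordinate of $w_\nu$ divided by $T$.
\end{itemize}
By Section 5 they converge jointly in law along a subsequence. We denote expectation in the limit by $\mathbf E$.

The limit law is stationary under $\Z^2$. The increments of $r$ and the variables $F_N$ are integrable. The variable $\mathfrak t$ and the event
$$\Omega_0=\{r(0)=\infty,\ L-r(0)=\infty\}$$
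are invariant.

By the ergodic theorem, $r$ has an asymptotic slope $s$ along the time axis and an asymptotic slope $\kappa$ along the space axis. Parallel lines have the same slope, because the increments between them are stationary. So $p=(s,\kappa)$ is the conditional mean of the gradient of $r$ given the invariant $\sigma$-field. Outside $\Omega_0$, one of $r$ and $L-r$ is a finite stationary field, so $p=0$ there.

\begin{prop}\label{key}
$\mathbf E[\Phi(p)1_{\Omega_0}]\leq\mathsf c$.
\end{prop}
\pf Fix $H$ and $\eta>0$. We choose parameters in the following order:
\begin{itemize}
\item a small $\epsilon$, and then a large integer $R$;
\item a finite $\epsilon/(10R)$-net $\mathcal P$ of $\{|p|\leq H\}$;
\item a small $\vartheta$, then a large $N$, and finally a large $n_0$.
\end{itemize}
The limit $\nu\to\infty$ is taken last. Put $\ell=Rn_0$ and $I=[0,\ell]$. Let $I'$ and $I''$ be the neighbourhoods of $I$ of radii $d_0$ and $2d_0$, where $d_0=\lceil R^{2/3}n_0\rceil$. We describe tests at the origin and then translate them.

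\smallskip
\noindent\underline{Step 1: typical boxes}. For $p\in\mathcal P$ and $n_0<n\leq2n_0$, put $X=1_IM^p_{1,n}$ and $K=M^p_{0,1}$. By convexity and Proposition \ref{dos}, for a fixed constant $C\geq1$,
\begin{equation}\label{scale}
\V(CX)-\V(X)\leq n^{-1}\log C\cdot\V(\e^nX)\leq C_H\ell\log C .
\end{equation}
In particular $\V(X)-\V(XK)\geq-C_H\ell$.

The means of $\V(X)-\V(XK)$ telescope when summed over $n$, and the sum is at most $C_Hn_0\ell$. So we can fix $n$ for which the sum of these means over $p\in\mathcal P$ is $O(\ell)$. Call $x$ \emph{typical} if, for all $p\in\mathcal P$,
\begin{equation}\label{typ}
\V(\e^{-\epsilon n}X)\geq(\Phi(p)-\eta)n\ell,\qquad\V(XK)\geq\V(X)-C_2\ell .
\end{equation}
By Proposition \ref{dos} and Markov's inequality, $x$ is typical with $\PP$-probability at least $1-\eta$. The constant $C_2$ does not depend on $\vartheta$, $N$ or $n_0$.

\smallskip
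\noindent\underline{Step 2: most expanding directions can be reached by point sources}. Let $x$ be typical. Let $\mathcal S$ be the span of the right singular vectors of $X$ with singular values $\sigma_i\geq1/\vartheta$. Since $n\dim\mathcal S\leq\V(\e^nX)$, we have $\dim\mathcal S\leq C_H\ell$. The smaller singular values contribute at most $C_\vartheta\e^{-2\epsilon n}\V(X)\leq1$ to $\V(\e^{-\epsilon n}X)$. Hence
\begin{equation}\label{sumlog}
\sum_{\sigma_i\geq1/\vartheta}\log\sigma_i\geq(\Phi(p)-\eta)n\ell-1 .
\end{equation}

Use the singular value decomposition of $K^*|_{\mathcal S}$ to split $\mathcal S=\mathcal S_0\oplus\mathcal S_1$ orthogonally, with $\|K^*\phi\|\geq\vartheta\|\phi\|$ on $\mathcal S_0$ and $\|K^*\phi\|\leq\vartheta\|\phi\|$ on $\mathcal S_1$. Let $P_0$ and $P_1$ be the orthogonal projections.

We have $KK^*\leq C^2(1-(1-\vartheta^2)P_1)$, with $C\geq1$ depending only on $H$. Put $\mathcal H=C^2X^*X$. On $\mathcal S$ we have $\mathcal H(1+\mathcal H)^{-1}\geq1-\vartheta^2$. Therefore
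$$\e^{2\V(XK)}\leq\det(1+\mathcal H)\det\big(1-(1-\vartheta^2)P_1\mathcal H(1+\mathcal H)^{-1}P_1\big)\leq\e^{2\V(CX)}(2\vartheta^2)^{\dim\mathcal S_1}.$$
By (\ref{scale}) and (\ref{typ}), we can choose $\vartheta$ so that $\dim\mathcal S_1\leq\epsilon\ell$.

Let $z_i$ be the points of $N^{-1}\Z$ in $I'$. Define $\mathcal T\phi=(K^*\phi(z_i))_i$ for $\phi\in\mathcal S_0$. By (\ref{gauss}) and the interior estimate, $\|K^*\phi\|_{H^1}\leq C_H\|\phi\|$. Also $\phi=X^*\phi'$ with $\|\phi'\|\leq\|\phi\|$, so $K^*\phi$ is exponentially small in $n$ outside $I'$. Comparing the Riemann sum with the integral, we get for large $N$
\begin{equation}\label{samp}
|\mathcal T\phi|\geq\tfrac12\vartheta\sqrt N\,\|\phi\| .
\end{equation}

\smallskip
\noindent\underline{Step 3: the tests}. Take $t_1=-1$, $t_0=0$ and $t_2=n$. Put $r_0=r(-1,0)$, which is $\mathscr F_{t_1}$-measurable. Let $\rho$ be the largest dyadic number not exceeding $n^{-C_1}$.

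A test is specified by $p=(s,\kappa)\in\mathcal P$ and by one probe of size $\rho$ for each $z_i$. This probe lies within distance $3/N$ of $(0,z_i)$, and its amplitude satisfies $|\log\alpha_i+r_0+\kappa z_i|\leq\epsilon n$. There are at most $\exp(C_N\ell\log n)$ tests, and each has $q_\tau\leq C_N\ell$. The event of the test is that the probes are active, $x$ is typical, and
\begin{equation}\label{event}
|v|\leq\e^{-n^2}\ \text{ on }[0,n]\times I'',\qquad|v(n,z)|\leq\e^{-r_0-sn-\kappa z+\epsilon n}\ \text{ for }z\in I .
\end{equation}

Let $X^{-1}$ denote the inverse of $X|_{\mathcal S}$, extended by zero on $(X\mathcal S)^\perp$. Define
$$\Pi_\tau U=P_0X^{-1}\big(1_I\e^{sn+\kappa z}U\big)\in\mathcal S_0 .$$
For a parameter vector $e$, let $b_i$ be the strengths given by (\ref{point}), and put $\tilde b_i=\e^{\kappa z_i}b_i$. Let $E_\tau$ consist of those $e$ for which $\tilde b$ lies in the range of $\mathcal T$. Its dimension is $k_\tau=\dim\mathcal S_0$.

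We check (T.2) for tests whose intervals $I''$ do not overlap. By (\ref{event}), $c=f'(x)+O(\e^{-n^2})$ on $[0,n]\times I''$. Let $\bar U_e$ be the solution of (\ref{U}) with $c$ replaced by $f'(x)$ for $t\geq0$. By (\ref{gauss}) and Duhamel's formula, both $\sup|U_e(n)-\bar U_e(n)|$ and the sum of the suprema of $|U_e(n)|$ over the intervals $I$ of the other tests are at most
$$\e^{Cn-R^{4/3}n/C}\sum_i|b_i| .$$
The exponential weights and the maps $\Pi_{\tau'}$ contribute factors of at most $\e^{C_HRn}$. So for large $R$, both effects are at most $\e^{-n}|\tilde b|$.

Next, $\Pi_\tau\bar U_e(n)=P_0(\e^{s+\kappa z}\bar U_e(1))$. Apply (\ref{point}), and move each source to $(0,z_i)$ using the Lipschitz bound for the kernel. This gives
$$\Pi_\tau\bar U_e(n)=\mathcal T^*\tilde b+O\big((N^{-1}+\rho^{1/5})\sqrt N\,|\tilde b|\big),$$
with a constant depending only on $H$. For $e\in E_\tau$ and large $N$, (\ref{samp}) now yields
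$$|\Pi_\tau U_e(n)|\geq|\tilde b|\geq\lambda_\tau|e|,\qquad\lambda_\tau=\e^{-r_0-2\epsilon n}.$$
This proves (T.2).

For (T.1), the second bound in (\ref{event}) shows that $\Pi_\tau v(n)$ lies in
$$Y_\tau=\e^{-r_0+2\epsilon n}P_0\{\phi\in\mathcal S:\|X\phi\|\leq1\}.$$
A $k$-dimensional projection of an ellipsoid has volume at most $6$ times the product of the $k$ longest semi-axes. Therefore
$$\lambda_\tau^{-k_\tau}|Y_\tau|\leq6\,\e^{4\epsilon nk_\tau}\|X\|^{\dim\mathcal S_1}\prod_{\sigma_i\geq1/\vartheta}\sigma_i^{-1}.$$
We have $\|X\|\leq\e^{C_Hn}$. By Step 2, for small $\epsilon$ condition (T.1) holds with the gain $\gamma_\tau=(\Phi(p)-2\eta)n\ell$.

\smallskip
\noindent\underline{Step 4: the entropy bound}. Let $\gamma(w)$ be the largest gain, as in (\ref{expo}), of the tests translated to $w\in W$. Apply (\ref{expo}) with $\theta'=\theta$, and then (\ref{dv}), on each coset of $(n+1)\Z\times|I''|\Z$. Averaging over the cosets gives
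\begin{equation}\label{up}
\theta\limsup_\nu\frac{E_{\QQ_\nu}\gamma(w_\nu)}{(n+1)|I''|}\leq\mathsf c+C_{N,\theta}\frac{\log n}n .
\end{equation}

\smallskip
\noindent\underline{Step 5: the events occur}. In the limit law, the ergodic theorem and stationarity give, in probability as $n_0\to\infty$,
$$\max_{t\in\{-1,0,n\}}\ \max_{z\in I''}|r(t,z)-r(0)-st-\kappa z|=o(n),\qquad\max_{z\in I''}F_N(0,z)=o(n).$$
On $\{|p|\leq H\}$, replace $p$ by the nearest point $\hat p\in\mathcal P$. With probability tending to one, the first maximum is then less than $\epsilon n/3$ and the second is less than $\epsilon n/10$. On $\Omega_0$ we also have $r>n^2$ and $L-r>n$ on all unit squares that meet the box.

These are finitely many open conditions. Suppose they hold for a pair $(x,y)$, and that $x$ is typical. Then (\ref{event}) holds with $\hat p$. Lemma \ref{exist}, applied with $F=n$ to the $N$-cells ending at time $0$, supplies the required active probes. So $\gamma\geq(\Phi(\hat p)-2\eta)n\ell$.

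The marginals of $\QQ_\nu$ have bounded densities, so $x$ is atypical with probability $O(\eta)$. By the portmanteau theorem,
$$\liminf_\nu\frac{E_{\QQ_\nu}\gamma(w_\nu)}{n\ell}\geq\mathbf E\big[\Phi(p)1_{\Omega_0}1_{\{|p|\leq H\}}\big]-C\eta,$$
where $C$ depends only on $H$ and on the density bound. Combine this with (\ref{up}), noting that $|I''|/\ell=1+O(R^{-1/3})$. Let $n_0\to\infty$, $R\to\infty$, $\eta\to0$, $\theta\to1$, and finally $H\to\infty$. \eop

\noindent{\em Proof of Theorem \ref{cost}{\rm(ii)}}. Let $j\in\Z$. By part (i), the positive parts of $r(w_\nu+(1,j))-r(w_\nu)$ are uniformly integrable. So the mean of the limit of these increments is at least the upper limit of their means. The same holds after multiplication by $\mathfrak t$.

The spatial shift by $j$ changes the means by $O(L/|\Lambda|)=o(1)$. Summing by parts in time, and using the invariance of $\mathfrak t$, we obtain
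$$\mathbf E[s+j\kappa]\geq\liminf_\nu\frac{\bar r_T-\bar r_0}T,\qquad\mathbf E[\mathfrak t(s+j\kappa)]\geq\liminf_\nu\frac1T\Big(\bar r_T-\frac1T\sum_{t<T}\bar r_t\Big).$$
Taking a convex combination, we may replace $j$ by the real number $b'$.

Recall that $p=0$ outside $\Omega_0$ and that $\Phi\geq0$. The hypothesis on $\Phi$ therefore gives
$$\Phi(p)1_{\Omega_0}\geq a1_{\Omega_0}+b(s+b'\kappa),\qquad\Phi(p)1_{\Omega_0}\geq b\,\mathfrak t\,(s+b'\kappa).$$
The probability of $\Omega_0$ is at least $\pi$. Taking expectations and applying Proposition \ref{key} proves (\ref{c1}) and (\ref{c2}). \eop

\end{document}
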